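# Precise moment and large deviation estimates for random multiplicative functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a Steinhaus or Rademacher random multiplicative function. We prove an asymptotic formula for $\mathbb E|\sum_{n\le x}f(n)|^{2q}$ for every real $q>1$. In the Steinhaus case we also find the precise asymptotics of $\mathbb P[|\sum_{n\le x}f(n)|>\sqrt x(\log x)^\rho]$ for every $\rho>0$, and of the pseudomoments of the Riemann zeta function of every positive order.

*Keywords:* random multiplicative function, moments, large deviations, pseudomoments, Euler product. *MSC:* 11K65, 60F10.

## 1. Introduction

Random multiplicative functions go back to Wintner [19], who used them to model the Möbius function. Let $\{f(p)\}$ be independent random variables indexed by the primes. In the *Steinhaus* model they are uniform on the unit circle and $f$ is completely multiplicative. In the *Rademacher* model they are uniform on $\{-1,1\}$, and $f$ is multiplicative and supported on squarefree integers. Unless stated otherwise, $f$ is Steinhaus. We study
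$$S_x=\frac1{\sqrt x}\sum_{n\le x}f(n).$$

The basic question concerns the size of $S_x$. Orthogonality gives $\mathbb E|S_x|^2\to1$, but the other moments are far from Gaussian. For $0<q<1$, Harper [11] proved Helson's conjecture in the form $\mathbb E|S_x|^{2q}\asymp(\log\log x)^{-q/2}$. The limit law of the renormalized sum was then identified by Gorodetsky and Wong [9]. For *integers* $q\ge2$, Harper, Nikeghbali and Radziwiłł [12], and independently Heap and Lindqvist [13], obtained
$$\mathbb E|S_x|^{2q}\sim\mathcal C_1(q)(\log x)^{(q-1)^2}.\tag{1.1}$$
Their proofs count solutions of $n_1\cdots n_q=m_1\cdots m_q$, so they are confined to integers. For real $q>1$ the order of magnitude is due to Harper [10]:
$$\mathbb E|S_x|^{2q}\asymp_q(\log x)^{(q-1)^2}.\tag{1.2}$$
As far as we know, (1.1) has remained open for every non-integer $q>1$.

Our first result is that (1.1) holds for all real $q>1$ (Theorem 2.1). The second concerns large deviations. From (1.2) and Markov's inequality one gets $\mathbb P[|S_x|>(\log x)^\rho]\ll(\log x)^{-\rho^2-2\rho}$. We show (Theorem 2.2) that for all $\rho>0$
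$$\mathbb P\big[|S_x|>(\log x)^\rho\big]\sim\frac{\mathcal C_1(1+\rho)}{2(1+\rho)\sqrt{\pi\log\log x}}\,(\log x)^{-\rho^2-2\rho}.$$

We then turn to the weighted sum $W_x=\sum_{n\le x}f(n)n^{-1/2}$. Its moments are the pseudomoments of the zeta function,
$$\mathbb E|W_x|^{2q}=\lim_{T\to\infty}\frac1T\int_0^T\Big|\sum_{n\le x}n^{-1/2-it}\Big|^{2q}dt.$$
Conrey and Gamburd [6] found their asymptotics for integer $q$. For all real $q>0$ one has
$$\mathbb E|W_x|^{2q}\asymp_q(\log x)^{q^2}.\tag{1.3}$$
The lower bound, and the upper bound for $q>1/2$, are due to Bondarenko, Heap and Seip [3]. The remaining upper bound is due to Gerspach [8]. Tails of $W_x$ were studied on the logarithmic scale by Aymone, Heap and Zhao [1]. Theorem 2.3 gives precise asymptotics of both the moments and the large deviations. Finally, Theorem 2.4 settles the moments of order $2q>2$ in the Rademacher model.

The scheme of the proofs comes from the work of Buraczewski and Dyszewski [5] on branching processes in random environment. They compare the population with a multiplicative random walk through a telescoping sum. The $\alpha$-th moments of the one-step errors grow at a strictly smaller exponential rate than those of the walk. Because of this moment gap, only the first $O(\log n)$ of $n$ generations have to be treated exactly. They produce an independent prefactor, which changes only the constant in the Bahadur–Rao–Petrov asymptotics [14].

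Here the generations are the dyadic scales between $1/\log x$ and $1$, and the random walk is an Euler product. The additional difficulty is that $S_x$ involves about $\log x$ correlated Euler products, and we must show that a single one accounts for a large value. Our moment gap is therefore a bilinear estimate. Conditioning on the small primes before passing to an integer moment is a device of Harper [10, 11]. The reduction to separated pairs of intervals is borrowed from Fourier restriction theory [4, 17]. The constant in (1.1) arises in the same way as Pickands' constant [15].

Section 2 contains the statements. The moment gap and Theorem 2.1 are proved in Section 3, and Theorem 2.2 in Section 4. Sections 5 and 6 treat $W_x$ and the Rademacher model. The letter $c$ denotes an unimportant positive constant whose value may vary. Implied constants may depend on the exponents under consideration.

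## 2. Main results

### 2.1. Definitions and notation

Throughout, $x$ is large and
$$L=\log x,\qquad \ell=\log L,\qquad \sigma=\tfrac12+\tfrac1L,\qquad \alpha=2q.$$
We write $\|\cdot\|_\alpha$ for the norm of $L^\alpha(\mathbb P)$. The usual arithmetic factor is
$$a(q)=\prod_p\Big(1-\frac1p\Big)^{q^2}\sum_{m\ge0}\binom{m+q-1}{m}^2p^{-m}.$$
Let $B$ be a complex Brownian motion with $\mathbb E|B_u|^2=u$. Define the continuous processes
$$G(\tau)=\int_0^\infty e^{-u}(e^{-i\tau u}-1)\frac{dB_u}{\sqrt u},\qquad \Xi_q(\tau)=\frac{2^{q/2}e^{G(\tau)}}{(2+i\tau)^q},\qquad\tau\in\mathbb R.$$

### 2.2. Moments and large deviations of $S_x$

**Theorem 2.1.** *For every real $q>1$ the limit*
$$\gamma_1(q)=\lim_{K\to\infty}\frac{2\pi}K\,\mathbb E\Big|\frac1{2\pi}\int_0^Ke^{1+i\tau}\,\Xi_q(\tau)\,d\tau\Big|^{2q}$$
*exists in $(0,\infty)$, and*
$$\mathbb E|S_x|^{2q}\sim\mathcal C_1(q)L^{(q-1)^2},\qquad \mathcal C_1(q)=a(q)\,\frac{\Gamma(2q-1)}{\Gamma(q)^2}\,\gamma_1(q).$$

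We do not have a closed formula for $\gamma_1(q)$. Of (1.2) we use only the lower bound, and only to see that $\gamma_1(q)\ne0$.

**Theorem 2.2.** *For every $\rho>0$,*
$$\mathbb P\big[|S_x|>L^\rho\big]\sim\frac{\mathcal C_1(1+\rho)}{2(1+\rho)\sqrt{\pi\ell}}\,L^{-\rho^2-2\rho}.$$

### 2.3. Moments and large deviations of $W_x$

**Theorem 2.3.** *For every real $q>0$ the limit*
$$\gamma_2(q)=\lim_{K\to\infty}\mathbb E\Big|\frac1{2\pi}\int_{-K}^K\frac{e^{1+i\tau}}{1+i\tau}\,\Xi_q(\tau)\,d\tau\Big|^{2q}$$
*exists in $(0,\infty)$. With $\mathcal C_2(q)=a(q)\gamma_2(q)$ we have*
$$\mathbb E|W_x|^{2q}\sim\mathcal C_2(q)L^{q^2},\qquad \mathbb P\big[|W_x|>L^q\big]\sim\frac{\mathcal C_2(q)}{2q\sqrt{\pi\ell}}\,L^{-q^2}.$$

The last formula is the analogue for partial sums of a conjecture of Radziwiłł [16] on the zeta function itself: the Gaussian tail is corrected by the moment constant.

### 2.4. The Rademacher case

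Put $q_0=(1+\sqrt5)/2$ and
$$N_q(x)=\begin{cases}L^{(q-1)^2},&1<q<q_0,\\ L^{(q-1)^2}\ell,&q=q_0,\\ L^{q(2q-3)},&q>q_0.\end{cases}$$
For Rademacher $f$, Harper [10] proved that
$$\mathbb E|S_x|^{2q}\asymp_qN_q(x).\tag{2.1}$$
Asymptotics for integer $q$ are in [12, 13].

**Theorem 2.4.** *Let $f$ be Rademacher. For every real $q>1$ there is $\mathcal C_3(q)\in(0,\infty)$ such that $\mathbb E|S_x|^{2q}\sim\mathcal C_3(q)N_q(x)$.*

## 3. Auxiliary results and proof of Theorem 2.1

### 3.1. Moments of Euler products

The function
$$F(s)=\sum_nf(n)n^{-s}=\prod_p(1-f(p)p^{-s})^{-1}$$
is a.s. analytic and nonzero for $\Re s>1/2$. At each such point the product converges in every $L^\beta(\mathbb P)$, $\beta<\infty$. For $1/L\le h\le2$ write $F=\Pi_hR_h$, where $\Pi_h$ is the product over the primes with $\log p\le1/h$. The two factors are independent, and their laws are invariant under vertical shifts.

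Mertens' estimates give $\sum_{\log p\le1/h}(\log p)/p\ll1/h$ and $\sum_{\log p>1/h}p^{-1-h}\ll1$. Hence
$$\sum_{\log p\le1/h}p^{-1-z-it}=\log\zeta(1+h+it)+O(1),\qquad|z|\le6h,\ t\in\mathbb R.\tag{3.1}$$
For $0<u\le2$ we have the classical bounds [18, Chapter III]
$$|\zeta(1+u+it)|\asymp\frac1{u+|t|}\quad(|t|\le2),\qquad|\zeta(1+u+it)|^{\pm1}\ll\log^7(2+|t|)\quad(|t|\ge1).$$
Put $k_h(t)=\exp\big(\Re\sum_{\log p>1/h}p^{-2\sigma-it}\big)$. By (3.1), $k_h(t)\asymp|\zeta(2\sigma+it)/\zeta(1+h+it)|$, and so
$$k_h(t)\ll\frac h{1/L+|t|}\quad(|t|\le h),\qquad k_h(t)\ll\log^c(2+|t|)\quad(|t|\ge h/4).\tag{3.2}$$

**Lemma 3.1.** *For $q>0$ we have $\mathbb E|F(\sigma)|^{2q}\sim a(q)(L/2)^{q^2}$. If $\beta>0$, $1/L\le h\le2$ and $I$ is an interval of length at most $h$, then*
$$\mathbb E\sup_{t\in I}\big(|\Pi_h(\sigma+it)|+h|\Pi_h'(\sigma+it)|\big)^\beta\ll h^{-\beta^2/4},\qquad \mathbb E\sup_{|t|\le1/L}|R_h(\sigma+it)|^\beta\ll(hL)^{\beta^2/4}.$$

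*Proof.* For $\Re s\ge2/5$, Parseval's identity gives
$$\mathbb E|1-f(p)p^{-s}|^{-\beta}=\sum_{m\ge0}\binom{m+\beta/2-1}m^2p^{-2m\Re s}=1+\frac{\beta^2}4p^{-2\Re s}+O(p^{-4\Re s}).$$
Thus $\mathbb E|F(\sigma)|^{2q}\sim a(q)\zeta(2\sigma)^{q^2}$, which is the first claim.

The bound for $\Pi_h$ is trivial if $h\ge1/20$. Otherwise (3.1) yields $\mathbb E|\Pi_h(s)|^\beta\ll h^{-\beta^2/4}$ in the $2h$-neighbourhood of the segment $\sigma+iI$. Since $|\Pi_h|^\beta$ is subharmonic, its supremum over the $h$-neighbourhood is at most a constant times its average over the $2h$-neighbourhood. Cauchy's estimate then handles the derivative.

Similarly, $\mathbb E|R_h(s)|^\beta\ll(hL)^{\beta^2/4}$ for $\Re s\ge\sigma-1/(2L)$, and we use subharmonicity on discs of radius $1/(2L)$. ∎

Let $\widetilde{\mathbb P}$ be the probability measure with density proportional to $|F(\sigma)|^{2q}$. Under $\widetilde{\mathbb P}$ the variables $f(p)$ are independent, with densities $1+2qp^{-\sigma}\Re z+O(p^{-2\sigma})$ on the unit circle. Therefore
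$$\widetilde{\mathbb E}f(p)=qp^{-\sigma}+O(p^{-2\sigma}),\qquad\widetilde{\mathbb E}f(p)^2=O(p^{-2\sigma}).\tag{3.3}$$

**Lemma 3.2.** *If $q>0$ and $\psi$ is bounded, measurable and compactly supported, then*
$$L^{-q^2}\,\mathbb E\Big|\int\psi(\tau)F(\sigma+i\tau/L)\,d\tau\Big|^{2q}\to a(q)\,\mathbb E\Big|\int\psi(\tau)\Xi_q(\tau)\,d\tau\Big|^{2q}.$$

*Proof.* Put $Q(\tau)=F(\sigma+i\tau/L)/F(\sigma)$. By Lemma 3.1 it suffices to show two things under $\widetilde{\mathbb P}$. First, $Q$ converges in law, locally uniformly, to $(1+i\tau/2)^{-q}e^{G(\tau)}$. Second, the supremum of $|Q|$ over a compact set has bounded moments of every order.

*Step 1: finite-dimensional distributions.* We have
$$\log Q(\tau)=\sum_p\sum_{m\ge1}\frac{f(p)^m}{mp^{m\sigma}}\big(p^{-im\tau/L}-1\big).$$
By (3.3) and dominated convergence, the part with $m\ge2$ tends to $0$ in $L^2(\widetilde{\mathbb P})$. The terms with $m=1$ are independent and uniformly $O(1/L)$. For $\Re z,\Re z'>0$, the pole of $\zeta$ gives
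$$\sum_p\big(p^{-1-z/L}-p^{-1-z'/L}\big)\to\log\frac{z'}z=\int_0^\infty(e^{-zu}-e^{-z'u})\frac{du}u.\tag{3.4}$$
By (3.3) and (3.4), the mean of their sum tends to $-q\log(1+i\tau/2)$. Its covariances tend to those of $G$, and its pseudo-covariances tend to $0$. Lindeberg's theorem now applies.

*Step 2: moments and tightness.* Let $\tau$ lie in a bounded part of the strip $|\Im\tau|\le1/2$. Put $s=\sigma+i\tau/L$, $\sigma'=\sigma-1/(2L)$ and $\delta_p=p^{-s}-p^{-\sigma}$. Then $|\delta_p|\ll p^{-\sigma'}\min(1,(\log p)/L)$. The factor of $|Q(\tau)|^\beta$ at $p$ is
$$\Big|1+\frac{f(p)\delta_p}{1-f(p)p^{-s}}\Big|^\beta\le1+\beta\,\Re\big(f(p)\delta_p\big)+O\big(|\delta_p|p^{-\sigma'}\big).$$
By (3.3), its mean is at most $1+O(p^{-1-1/L}(\log p)/L)$. The product of these bounds is $O(1)$, so $\widetilde{\mathbb E}|Q(\tau)|^\beta\ll1$. Subharmonicity gives the same bound for the supremum over compact subsets of the open strip. Montel's theorem gives tightness. ∎

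### 3.2. Integrals of $F$ and the moment gap

For a bounded, compactly supported, measurable function $v$ put
$$X(v)=\int v(t)F(\sigma+it)\,dt.$$
Our two sums correspond to the weights
$$w(t)=\frac e{2\pi}\,\frac{x^{it}}{\sigma+it},\qquad\widetilde w(t)=\frac e{2\pi}\,\frac{x^{it}}{1/L+it}.$$

**Lemma 3.3.** *For every $\alpha>0$ there is $A\ge1$ such that, for $L^A\le T\le2L^A$,*
$$\mathbb E\big|S_x-X(w\mathbf 1_{[-T,T]})\big|^\alpha+\mathbb E\big|W_x-X(\widetilde w\mathbf 1_{[-T,T]})\big|^\alpha\ll1.$$

*Proof.* The Dirichlet series of $F(\sigma+it)$ converges in $L^2(\mathbb P)$ uniformly in $t$, so we may integrate it termwise. By the truncated Perron formula [7, Chapter 17], each difference has the form $\sum\varepsilon_nf(n)$ with
$$|\varepsilon_n|\ll n^{-\sigma}\min\big(1,(T|\log(x/n)|)^{-1}\big).$$
Splitting at $|\log(x/n)|=T^{-1/2}$, we see that its second moment is $\ll T^{-1/2}+L/T$.

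Take an integer $r>\max(q,1)$. The Cauchy–Schwarz inequality and the submultiplicativity of the divisor function $d_r$ give
$$\Big\|\sum\varepsilon_nf(n)\Big\|_{2r}^2\le\sum d_r(n)|\varepsilon_n|^2\ll\zeta(2\sigma)^r\ll L^r.$$
For large $A$ the claim follows from these two bounds and Hölder's inequality. ∎

The next lemma is the main estimate. Put $\kappa_r=(r-1)^2/r$.

**Lemma 3.4.** *Let $q>0$ and $1/L\le h\le2$. Let $v_1,v_2$ be bounded by $1$ and supported in intervals $I_1,I_2$ of length at most $h$.*

*(a) If $r\ge q$ is an integer, then*
$$\mathbb E|X(v_1)|^{2q}\ll h^{2q-q^2}(hL)^{q\kappa_r}\log^c(2hL).$$

*(b) If $r\ge q/2$ is an integer and $\Delta=\operatorname{dist}(I_1,I_2)\ge h/4$, then*
$$\mathbb E|X(v_1)X(v_2)|^q\ll h^{2q-q^2}(hL)^{q\kappa_r}\log^c(2hL)\log^c(2+\Delta).$$

*Proof.* Fix $n\ge1$. Computing the expectation prime by prime, we obtain
$$\Big|\mathbb E\prod_{j\le n}R_h(\sigma+it_j)\overline{R_h(\sigma+is_j)}\Big|=\prod_{\log p>1/h}\Big|1+\sum_{j,m\le n}p^{-2\sigma-i(t_j-s_m)}+O(p^{-2})\Big|\ll\prod_{j,m\le n}k_h(t_j-s_m).\tag{3.5}$$
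For an interval $I$ of length at most $h$ we claim that
$$\int_{I^{2r}}\prod_{j,m\le r}k_h(t_j-s_m)\,dt\,ds\ll h^{2r}(hL)^{(r-1)^2}\log^{2r-1}(2hL).\tag{3.6}$$
Indeed, by (3.2), each of the $(r-1)^2$ factors with $j,m\ge2$ is $\ll hL$. Integrate the remaining factors over $t_2,\dots,t_r,s_2,\dots,s_r$ and then over $s_1$. Each of these $2r-1$ integrations gives $O(h\log(2hL))$. The variable $t_1$ contributes at most $h$.

Let $\mathbb E_h$ denote expectation conditional on $\{f(p):\log p\le1/h\}$, and let $\Pi^*=\sup_{t\in I_1\cup I_2}|\Pi_h(\sigma+it)|$. Expanding the power and using (3.5) and (3.6), we get
$$\mathbb E_h|X(v_1)|^{2r}\ll(h\Pi^*)^{2r}(hL)^{(r-1)^2}\log^c(2hL).$$
For (b) use (3.5) with $n=2r$. By (3.2), a factor linking a variable in $I_1$ to a variable in $I_2$ is $\ll\log^c(2+\Delta)$. The other factors form two integrals of the type (3.6). Hence
$$\mathbb E_h|X(v_1)X(v_2)|^{2r}\ll(h\Pi^*)^{4r}(hL)^{2(r-1)^2}\log^c(2hL)\log^c(2+\Delta).$$
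Apply the conditional Jensen inequality, with exponent $q/r$ in (a) and $q/(2r)$ in (b). To finish, note that $\mathbb E(\Pi^*)^{2q}\ll h^{-q^2}$ by Lemma 3.1. ∎

For the rest of this section let $q>1$, and define $M$ by
$$M^\alpha=L^{(q-1)^2}.$$
For $r=\lceil q/2\rceil$ we have $q\kappa_r<(q-1)^2$. This is clear for $q\le2$, where $\kappa_r=0$. For $q>2$ we have $r<q/2+1$, so $q\kappa_r<q^3/(2q+4)$, and
$$(2q+4)(q-1)^2-q^3=(q-2)(q^2+2q-2)>0.$$
Moreover $h^{2q-q^2}=M^\alpha h(hL)^{-(q-1)^2}$. Therefore there is $\eta=\eta(q)\in(0,1)$ such that, in the setting of part (b),
$$\mathbb E|X(v_1)X(v_2)|^q\ll M^\alpha h\,(hL)^{-\eta}\log^c(2+\Delta).\tag{3.7}$$
The factor $(hL)^{-\eta}$ is the moment gap.

Given a weight $v$, write $Y(I)=X(v\mathbf 1_I)$. For an interval $I$ with halves $I',I''$ put
$$\mu(I)=\min\big(|Y(I')|,|Y(I'')|\big).$$
For a finite family $\mathcal I$ of disjoint intervals put
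$$Z(\mathcal I)=\Big(\sum_{I\in\mathcal I}|Y(I)|^\alpha\Big)^{1/\alpha},\qquad Z^*(\mathcal I)=\max_{I\in\mathcal I}|Y(I)|.$$
Both $|Y(I)|$ and $(|Y(I')|^\alpha+|Y(I'')|^\alpha)^{1/\alpha}$ lie within $\mu(I)$ of $\max(|Y(I')|,|Y(I'')|)$. Let $\mathcal I'$ consist of the halves of the members of $\mathcal I$. The triangle inequality for sequence norms then gives
$$|Z(\mathcal I)-Z(\mathcal I')|+|Z^*(\mathcal I)-Z^*(\mathcal I')|\le3\Big(\sum_{I\in\mathcal I}\mu(I)^\alpha\Big)^{1/\alpha}.\tag{3.8}$$

**Lemma 3.5.** *If $|v|\le1$ on an interval $I$ of length $h\in[1/L,2]$, then*
$$\mathbb E\mu(I)^\alpha\ll M^\alpha h(hL)^{-\eta},\qquad\mathbb E|Y(I)|^\alpha\ll M^\alpha h.$$

*Proof.* If $h<2/L$, both expectations are $\ll L^{q^2-\alpha}=M^\alpha/L$, by Minkowski's inequality and Lemma 3.1.

In general let $t_0$ be the midpoint of $I$, and let $I_u$ be the interval of length $u$ centred at $t_0$. Write $y(a,b)=|Y([t_0+a,t_0+b])|$. Applying $\min(a+a',b)\le\min(a,b)+\min(a',b)$ twice, we obtain
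$$\mu(I_u)\le\mu(I_{u/2})+\sqrt{y(-\tfrac u2,-\tfrac u4)\,y(0,\tfrac u2)}+\sqrt{y(-\tfrac u4,0)\,y(\tfrac u4,\tfrac u2)}.$$
In each product the two intervals are at distance $u/4$. By (3.7),
$$\|\mu(I_u)\|_\alpha\le\|\mu(I_{u/2})\|_\alpha+cM\big(u^{1-\eta}L^{-\eta}\big)^{1/\alpha}.$$
Iterate from $u=h$ until $u\in[1/L,2/L)$. Since $\eta<1$, the terms decrease geometrically, and the first bound follows.

For the second bound, bisect $I$ repeatedly until the pieces have length in $[1/L,2/L)$. The final family satisfies $\mathbb EZ^\alpha\ll hL\cdot M^\alpha/L$. By (3.8) and the first bound, bisecting the pieces of length $u$ changes $Z$ by $O(Mh^{1/\alpha}(uL)^{-\eta/\alpha})$ in norm. These errors sum to $O(Mh^{1/\alpha})$. ∎

### 3.3. Moments of $S_x$

Let $1\le K\le\sqrt L$ and $h_j=2^jK/L$. Choose $J$ with $h_J\in[1/2,1)$, and let $T\in[L^A,2L^A]$ be a multiple of $h_J$. For $0\le j\le J$ let $\mathcal I_j$ be the partition of $[-T,T)$ into intervals of length $h_j$. For $I\in\mathcal I_0$ with left endpoint $t_I$ define
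$$U_I=\int_0^Ke^{i\tau}F(\sigma+it_I+i\tau/L)\,d\tau,\qquad V_I=\frac{|w(t_I)U_I|}L.$$
Finally put $V=(\sum_IV_I^\alpha)^{1/\alpha}$ and $V^*=\max_IV_I$.

**Proposition 3.6.** *There is $\delta=\delta(q)>0$ such that, uniformly for $1\le K\le\sqrt L$,*
$$\big\||S_x|-V\big\|_\alpha+\big\||S_x|-V^*\big\|_\alpha\ll MK^{-\delta}.$$

*Proof.* Take $v=w$ and write $w_I=\sup_I|w|$.

*Step 1: the largest scale.* Let $\Sigma=\sum_{I\in\mathcal I_J}|Y(I)|$ and $E=\Sigma-Z^*(\mathcal I_J)$. Both $|Y([-T,T))|$ and $Z(\mathcal I_J)$ lie within $E$ of $Z^*(\mathcal I_J)$. Moreover
$$E^2\le\Sigma E\le\sum_I|Y(I)|\big(\Sigma-|Y(I)|\big)=\sum_{I_1\ne I_2}|Y(I_1)Y(I_2)|.$$
For distinct $I_1,I_2\in\mathcal I_J$ we have
$$\|Y(I_1)Y(I_2)\|_q\ll w_{I_1}w_{I_2}M^2L^{-\eta/\alpha}\ell^c.$$
For non-adjacent intervals this follows from (3.7). For adjacent ones $w_{I_1}\asymp w_{I_2}$. We then write the product as the maximum times the minimum, and use the Cauchy–Schwarz inequality with both bounds of Lemma 3.5.

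Since $\sum_{I\in\mathcal I_J}w_I\ll\ell$, Minkowski's inequality in $L^q(\mathbb P)$ gives $\|E\|_\alpha\ll ML^{-\eta/(2\alpha)}\ell^c$.

*Step 2: telescoping.* We have $\sum_{I\in\mathcal I_j}h_jw_I^\alpha\ll1$. By Lemma 3.5,
$$\mathbb E\sum_{I\in\mathcal I_j}\mu(I)^\alpha\ll M^\alpha(2^jK)^{-\eta}.$$
Summing (3.8) over $1\le j\le J$ yields
$$\|Z(\mathcal I_J)-Z(\mathcal I_0)\|_\alpha+\|Z^*(\mathcal I_J)-Z^*(\mathcal I_0)\|_\alpha\ll MK^{-\eta/\alpha}.$$

*Step 3: freezing the weight.* For $0\le t\le h_0$ we have $w(t_I+t)=w(t_I)x^{it}(1+O(h_0))$. By Hölder's inequality,
$$\sum_{I\in\mathcal I_0}\mathbb E\big||Y(I)|-V_I\big|^\alpha\ll h_0^{2\alpha-1}\int|w(t)|^\alpha\,\mathbb E|F(\sigma+it)|^\alpha dt\ll\frac{M^\alpha K^{2\alpha-1}}{L^\alpha}\le\frac{M^\alpha}K.$$

Combine the three steps with Lemma 3.3. Since $M$ is a positive power of $L$ and $K\le\sqrt L$, every error is $O(MK^{-\delta})$ for small $\delta$. ∎

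*Proof of Theorem 2.1.* All the $U_I$ have the law of $U=\int_0^Ke^{i\tau}F(\sigma+i\tau/L)\,d\tau$. Also
$$\int_{\mathbb R}(1/4+t^2)^{-q}dt=\frac{2\pi\,\Gamma(2q-1)}{\Gamma(q)^2}.$$
Treating $\sum_I|w(t_I)|^\alpha$ as a Riemann sum we obtain, uniformly for $1\le K\le\sqrt L$,
$$\mathbb EV^\alpha\sim\frac{\Gamma(2q-1)}{\Gamma(q)^2}\cdot\frac{2\pi}K\Big(\frac e{2\pi}\Big)^\alpha L^{1-\alpha}\,\mathbb E|U|^\alpha.\tag{3.9}$$
Now fix $K$. By Lemma 3.2, $\|V\|_\alpha/M$ converges to the number $c_K$ given by
$$c_K^\alpha=a(q)\frac{\Gamma(2q-1)}{\Gamma(q)^2}\cdot\frac{2\pi}K\,\mathbb E\Big|\frac1{2\pi}\int_0^Ke^{1+i\tau}\Xi_q(\tau)\,d\tau\Big|^\alpha.$$
By Proposition 3.6, the upper and lower limits of $\|S_x\|_\alpha/M$ are both $c_K+O(K^{-\delta})$. They are therefore finite and equal, and $c_K$ tends to their common value. This value is positive by (1.2). ∎

## 4. Large deviations of $S_x$

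### 4.1. Perturbations of the Euler product

The following lemma is the counterpart of the perturbed Petrov theorem in [5, Section 3].

**Lemma 4.1.** *Fix $q>0$ and $D>0$. Let $\psi=\psi_x$ be bounded by $1$ and supported in $[-\ell^D,\ell^D]$. Put $U=\int\psi(\tau)F(\sigma+i\tau/L)\,d\tau$, and assume that $\mathbb E|U|^\alpha\gg L^{q^2}$. Then*
$$\mathbb P[|U|>y]\ll\frac{\mathbb E|U|^\alpha}{y^\alpha\sqrt\ell}\qquad\text{for all }y>0.$$
*Moreover, uniformly for $y/L^q$ in compact subsets of $(0,\infty)$,*
$$\mathbb P[|U|>y]\sim\frac{\mathbb E|U|^\alpha}{\alpha\sqrt{\pi\ell}\;y^\alpha}.$$

*Proof. Step 1: factorization.* Let $K=\ell^D$ and $h=\ell^{D'}/L$, where $D'>D$. The variables
$$\Pi=\Pi_h(\sigma),\qquad H=\int\psi(\tau)R_h(\sigma+i\tau/L)\,d\tau$$
are independent. With suprema over $|t|\le K/L$,
$$|U-\Pi H|\le2K^2L^{-1}\sup|\Pi_h'(\sigma+it)|\,\sup|R_h(\sigma+it)|.$$
Apply Lemma 3.1, using $O(K)$ intervals of length $2/L$ for the second supremum. If $D'$ is large enough, then
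$$\mathbb E|U-\Pi H|^\alpha\ll K^{2\alpha+1}(hL)^{-\alpha}L^{q^2}\ll\ell^{-1}\,\mathbb E|U|^\alpha.\tag{4.1}$$
In particular $\mathbb E|\Pi|^\alpha\,\mathbb E|H|^\alpha\sim\mathbb E|U|^\alpha$.

*Step 2: extreme values of $H$.* The last relation and Lemma 3.1 show that $\mathbb E|H|^\alpha\gg1$. Lemma 3.1 also gives $\mathbb E|H|^{2\alpha}\ll\ell^c$. Thus
$$\mathbb E\big[|H|^\alpha;\ |\log|H||>\ell^{1/4}\big]\le e^{-\alpha\ell^{1/4}}\big(1+\mathbb E|H|^{2\alpha}\big)=o(\mathbb E|H|^\alpha).\tag{4.2}$$

*Step 3: deviations of $\Pi$.* Put
$$g(u)=\frac{e^{\alpha u}\,\mathbb P[\log|\Pi|>u]}{\mathbb E|\Pi|^\alpha}=\widetilde{\mathbb E}\big[e^{-\alpha(\log|\Pi|-u)};\ \log|\Pi|>u\big].$$
Under $\widetilde{\mathbb P}$, the variable $\log|\Pi|$ is a sum of independent terms $-\log|1-f(p)p^{-\sigma}|=O(p^{-1/2})$. By (3.3), their means are $qp^{-2\sigma}+O(p^{-3/2})$ and their variances are $\frac12p^{-2\sigma}+O(p^{-3/2})$. By (3.1), the sum has mean $q\ell+O(\log\ell)$ and variance $\ell/2+O(\log\ell)$. Let $\phi$ be the Gaussian density with the same mean and variance.

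The third absolute central moments have a bounded sum, so the error in the Berry–Esseen theorem is $O(\ell^{-3/2})$. The function $z\mapsto e^{-\alpha z}\mathbf 1_{z>0}$ has total variation $2$, and $|\phi'|\ll1/\ell$. Hence
$$g(u)=\phi(u)/\alpha+O(1/\ell)\qquad\text{uniformly in }u.$$
In particular $g\ll\ell^{-1/2}$ everywhere, and $g(u)\sim(\alpha\sqrt{\pi\ell})^{-1}$ uniformly for $|u-q\ell|\le2\ell^{1/4}$.

*Step 4: conclusion.* By independence,
$$\mathbb P[|\Pi H|>y]=y^{-\alpha}\,\mathbb E|\Pi|^\alpha\;\mathbb E\big[|H|^\alpha g(\log y-\log|H|);\ H\ne0\big].$$
Together with (4.2) and Step 3, this proves both claims with $\Pi H$ in place of $U$. By (4.1), for fixed $\varepsilon>0$,
$$\mathbb P[|U-\Pi H|>\varepsilon y]\ll(\varepsilon y)^{-\alpha}\ell^{-1}\,\mathbb E|U|^\alpha.$$
Compare $\{|U|>y\}$ with $\{|\Pi H|>(1\pm\varepsilon)y\}$. Taking $\varepsilon=1/2$ gives the first claim, and letting $\varepsilon\to0$ gives the second. ∎

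### 4.2. Conclusions

*Proof of Theorem 2.2.* Let $q=1+\rho$, so that $M^\alpha L^{-\alpha\rho}=L^{-\rho^2-2\rho}$. Apply Proposition 3.6 with $K=\ell^{1/\delta}$. Together with Theorem 2.1, it gives
$$\mathbb EV^\alpha\sim\mathcal C_1(q)M^\alpha,\qquad\mathbb E\big[V^\alpha-(V^*)^\alpha\big]\ll\frac{M^\alpha}\ell,\qquad\mathbb E\big||S_x|-V^*\big|^\alpha\ll\frac{M^\alpha}\ell.\tag{4.3}$$
By (3.9) we have $\mathbb E|U|^\alpha\asymp KL^{q^2}$, so Lemma 4.1 applies to $U$.

Fix $\lambda>0$, put $y=\lambda L^\rho$, and let $\nu$ be the number of $I\in\mathcal I_0$ with $V_I>y$. Then
$$0\le\nu-\mathbf 1_{\{V^*>y\}}\le y^{-\alpha}\big(V^\alpha-(V^*)^\alpha\big).$$
Taking expectations and using (4.3),
$$\mathbb P[V^*>y]=\sum_{I\in\mathcal I_0}\mathbb P\Big[|U|>\frac{\lambda L^q}{|w(t_I)|}\Big]+O\Big(\frac{M^\alpha}{y^\alpha\ell}\Big).$$
For a fixed $T_0$, use the asymptotic formula of Lemma 4.1 when $|t_I|\le T_0$, and its upper bound otherwise. The intervals with $|t_I|>T_0$ carry a fraction $O(T_0^{1-\alpha})$ of $\sum_I|w(t_I)|^\alpha$. Letting $x\to\infty$ and then $T_0\to\infty$, we find
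$$\mathbb P[V^*>\lambda L^\rho]\sim\frac{\mathbb EV^\alpha}{\alpha\sqrt{\pi\ell}\;y^\alpha}\sim\lambda^{-\alpha}\,\frac{\mathcal C_1(q)}{\alpha\sqrt{\pi\ell}}\,L^{-\rho^2-2\rho}.$$
By (4.3), for each fixed $\varepsilon>0$,
$$\mathbb P\big[\,||S_x|-V^*|>\varepsilon L^\rho\big]\ll_\varepsilon L^{-\rho^2-2\rho}/\ell.$$
Take $\lambda=1\pm\varepsilon$ and let $\varepsilon\to0$. ∎

## 5. Estimates for $W_x$

The weight $\widetilde w$ singles out the frequencies near $0$, so part (a) of Lemma 3.4 is enough here. Put
$$\widetilde U_K=X\big(\widetilde w\mathbf 1_{[-K/L,K/L]}\big)=\frac1{2\pi}\int_{-K}^K\frac{e^{1+i\tau}}{1+i\tau}\,F(\sigma+i\tau/L)\,d\tau.$$
When $\alpha<1$, we use the subadditivity of $\mathbb E|\cdot|^\alpha$ in place of Minkowski's inequality.

**Lemma 5.1.** *For every $q>0$ there is $\delta>0$ such that $\mathbb E|W_x-\widetilde U_K|^\alpha\ll L^{q^2}K^{-\delta}$ for $1\le K\le\sqrt L$.*

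*Proof.* Let $r=\lceil q\rceil$, so that $\kappa_r\le r-1<q$. Take $h_j$, $J$ and $T$ as in Section 3.3. For $0\le j<J$ we have $|\widetilde w|\le1/h_j$ on $\{h_j<|t|\le2h_j\}$. By Lemma 3.4(a), the integral over this set has $\alpha$-th moment
$$\ll L^{q^2}(2^jK)^{-q(q-\kappa_r)}\log^c(2^{j+1}K).$$
These bounds decay geometrically in $j$, so the total contribution of these sets is acceptable.

Cut $\{h_J<|t|\le T\}$ into intervals of length $h_J$. Apply Lemma 3.4(a) to each, with $r$ in place of $q$, and use Minkowski's inequality in $L^{2r}(\mathbb P)$. The integral over this set has $L^{2r}$-norm $\ll L^{\kappa_r/2}\ell^c$. Its $\alpha$-th moment is therefore $\ll L^{q\kappa_r}\ell^c$, which is smaller than $L^{q^2}$ by a power of $L$. Lemma 3.3 completes the proof. ∎

*Proof of Theorem 2.3.* For fixed $K$, Lemma 3.2 gives the limit of $L^{-q^2}\mathbb E|\widetilde U_K|^\alpha$. By Lemma 5.1, as $K\to\infty$ this limit approaches both the upper and the lower limit of $L^{-q^2}\mathbb E|W_x|^\alpha$, and these are finite. Hence $\gamma_2(q)$ exists and the moment formula holds. Positivity follows from the lower bound in (1.3).

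Next take $K=\ell^{1/\delta}$. Then $\mathbb E|W_x-\widetilde U_K|^\alpha\ll L^{q^2}/\ell$, and so $\mathbb E|\widetilde U_K|^\alpha\sim\mathcal C_2(q)L^{q^2}$. For fixed $\lambda,\varepsilon>0$, Lemma 4.1 and Markov's inequality give
$$\mathbb P[|\widetilde U_K|>\lambda L^q]\sim\frac{\lambda^{-\alpha}\mathcal C_2(q)}{\alpha\sqrt{\pi\ell}}\,L^{-q^2},\qquad\mathbb P[|W_x-\widetilde U_K|>\varepsilon L^q]\ll_\varepsilon\frac{L^{-q^2}}\ell.$$
Take $\lambda=1\pm\varepsilon$ and let $\varepsilon\to0$. ∎

## 6. Estimates in the Rademacher case

### 6.1. Preliminary bounds

Now $f$ is Rademacher, $q>1$ and $F(s)=\prod_p(1+f(p)p^{-s})$. The other notation is unchanged. Lemma 3.3 remains valid. In its proof one uses Bonami's inequality [2] in the form
$$\Big\|\sum\varepsilon_nf(n)\Big\|_{2r}^2\le\sum d_{2r-1}(n)|\varepsilon_n|^2.$$
By conjugation symmetry, $X(w\mathbf 1_{[-T,T]})=2\Re X(w\mathbf 1_{[0,T]})$.

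The law of $F$ is no longer invariant under shifts. Put $\theta=q^2-q$, so that $\theta<1$ exactly when $q<q_0$. Then
$$\mathbb E|1+f(p)p^{-s}|^\alpha=1+q^2p^{-2\Re s}+\theta\,\Re p^{-2s}+O(p^{-4\Re s}).\tag{6.1}$$
Hence, uniformly in $t$,
$$\mathbb E|F(\sigma+it)|^\alpha\sim b(t)\,(L/2)^{q^2}|\zeta(2\sigma+2it)|^\theta.\tag{6.2}$$
Here $b$ is a uniformly convergent Euler product, so it is continuous and bounded away from $0$ and $\infty$. Put
$$\Omega(t)=(1+t^{-\theta})\log^c(2+t).$$
For $t\ge0$, the expression (6.2) is $\ll L^{q^2}\Omega(t+1/L)$.

**Lemma 6.1.** *Consider intervals in $[0,\infty)$. Assume either that $q\le2$ or that the intervals lie in $[h,\infty)$. Then (3.7) and the first bound of Lemma 3.5 hold with an additional factor $\sup\Omega(t+h)$, the supremum being taken over the intervals involved.*

*Proof.* By (6.1), (3.1) and subharmonicity,
$$\mathbb E(\Pi^*)^\alpha\ll h^{-q^2}\sup\Omega(t+h).$$
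Since now $f(p)^2=1$, the right side of (3.5) acquires the further factors $k_h(t_j+t_m)\,k_h(s_j+s_m)$ for $j<m$.

Their arguments are at least $h/4$. This is clear if the intervals lie in $[h,\infty)$. If $q\le2$, then $r=1$, so the two variables belong to different intervals, and their sum is at least their distance. By (3.2), these factors contribute only a power of the logarithm in $\Omega$. This proves the analogue of (3.7).

In the proof of the first bound of Lemma 3.5, every $t\in I_u$ satisfies $t_0\le t+u\le4t_0$. The additional factor is therefore $\asymp\Omega(t_0)$ at each step of the iteration, including the last one, and the proof carries over. ∎

The bisection argument of Lemma 3.5 now applies to an interval $I$ as in Lemma 6.1, of length $h\in[1/L,2]$, and gives
$$\mathbb E|X(w\mathbf 1_I)|^\alpha\ll M^\alpha w_I^\alpha\int_I\Omega(t+1/L)\,dt.\tag{6.3}$$
Here we used that every subinterval $I'$ of length $u\ge1/L$ satisfies
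$$u\sup_{t\in I'}\Omega(t+u)\ll\int_{I'}\Omega(t+1/L)\,dt.\tag{6.4}$$

**Lemma 6.2.** *Fix $K\ge1$.*

*(a) The ratio $\mathbb E|\int_{-K}^Ke^{i\tau}F(\sigma+i\tau/L)\,d\tau|^\alpha/\mathbb E|F(\sigma)|^\alpha$ has a finite limit.*

*(b) Let $t=t_x>0$ be bounded with $tL\to\infty$, and let $\varphi=\varphi_x$ be real. Then*
$$\mathbb E\Big|\Re\Big(e^{i\varphi}\int_0^Ke^{i\tau}F(\sigma+it+i\tau/L)\,d\tau\Big)\Big|^\alpha\Big/\,\mathbb E|F(\sigma+it)|^\alpha$$
*has a finite limit, which depends only on $q$ and $K$.*

*Proof.* Put $s_0=\sigma+it$, with $t=0$ in (a). Let $\widetilde{\mathbb P}$ now have density proportional to $|F(s_0)|^\alpha$. Under it the $f(p)$ are independent, with means $\alpha\Re p^{-s_0}+O(p^{-2\sigma})$ and variances $1+O(1/p)$.

Let $Q(\tau)=F(s_0+i\tau/L)/F(s_0)$. Step 2 of Lemma 3.2 used only that $\widetilde{\mathbb E}f(p)\ll p^{-\sigma}$. It therefore again gives tightness and bounded moments. Furthermore
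$$\log Q(\tau)=\sum_pf(p)p^{-s_0}(p^{-i\tau/L}-1)-\frac12\sum_pp^{-2s_0}(p^{-2i\tau/L}-1)+o(1).$$
Up to $o(1)$, the means, covariances and pseudo-covariances are fixed linear combinations of the differences
$$\log\zeta(1+z/L+iu)-\log\zeta(1+z'/L+iu),\qquad u\in\{0,2t\},$$
with $z,z'$ fixed and $\Re z=\Re z'=2$. For $u=0$ these converge, as in (3.4). In case (b) those with $u=2t$ tend to $0$, because $\zeta'/\zeta\ll1/t$ on the relevant segment. By Lindeberg's theorem $Q$ converges in law, and in case (b) the limit does not depend on $t_x$. This proves (a).

For (b) it remains to show that $\arg F(s_0)$ is asymptotically uniform modulo $2\pi$ and independent of $Q$. Let $h=\sqrt{t/L}$. The primes with $\log p\le1/h$ contribute to $\log Q(\tau)$ a variable whose mean and variance are $O(1/(hL))=o(1)$.

On the other hand, $\arg\Pi_h(s_0)$ is a sum of independent terms of size $O(p^{-1/2})$. By (3.1), its variance is
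$$\sum_{\log p\le1/h}p^{-2\sigma}\sin^2(t\log p)+O(1)=\tfrac12\log(t/h)+O(1)\to\infty.$$
Fix an integer $m\ne0$. For $p$ large in terms of $m$, the characteristic function at $m$ of the term indexed by $p$ has modulus at most $1-m^2\operatorname{Var}/4$, where $\operatorname{Var}$ is the variance of that term. Hence $\widetilde{\mathbb E}e^{im\arg\Pi_h(s_0)}\to0$. Since $\Pi_h$ is independent of $R_h$, the claim follows. ∎

### 6.2. Proof of Theorem 2.4

Put $\widetilde M=N_q(x)^{1/\alpha}$. For each fixed $K$ we shall find a finite number $c_K$ such that
$$\limsup_{x\to\infty}\big|\,\|S_x\|_\alpha/\widetilde M-c_K\big|\ll K^{-\delta}.\tag{6.5}$$
As in Theorem 2.1, this proves convergence. The limit is positive by (2.1).

*Case 1: $q\le q_0$.* Here $q<2$, so Lemma 6.1 applies to all intervals in $[0,T)$. Also
$$M^\alpha\int_0^\infty\Omega(t+1/L)(1+t)^{-\alpha}dt\ll\widetilde M^\alpha.$$
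Repeat the proof of Proposition 3.6 on $[0,T)$ with $2\Re Y(I)$ in place of $Y(I)$. This quantity is additive in $I$ and bounded in modulus by $2|Y(I)|$, so (3.8) and the upper bounds remain available.

In Step 1, Lemma 6.1 and (6.3) introduce only powers of $\ell$. In Steps 2 and 3, by (6.4) and the last display, $M$ is replaced by $\widetilde M$. We obtain
$$\big\||S_x|-V\big\|_\alpha\ll\widetilde MK^{-\delta},\qquad V^\alpha=\sum_{I\in\mathcal I_0,\ t_I\ge0}\Big|\frac2L\Re\big(w(t_I)U_I\big)\Big|^\alpha.$$

Fix $K$ and a large $T_0$. By (6.2), the term indexed by $I$ has mean
$$\ll_KM^\alpha\int_I\Omega(t+1/L)(1+t)^{-\alpha}dt.$$
So the terms with $t_I<\ell/L$ contribute $o(\widetilde M^\alpha)$, and those with $t_I>T_0$ contribute $O_K(M^\alpha/T_0)$. Lemma 6.2(b) holds uniformly over the other terms, because $t_x$ and $\varphi_x$ are arbitrary. By (6.2) these terms contribute
$$\big(c_K'+o(1)\big)\,M^\alpha\int_{\ell/L}^{T_0}\frac{b(t)\,|\zeta(1+2it)|^\theta}{(1/4+t^2)^q}\,dt,$$
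where $c_K'$ depends only on $q$ and $K$.

If $\theta<1$, the integrand is integrable on $(0,\infty)$. If $\theta=1$, the integral is $\sim4^qb(0)\ell/2$. Letting $T_0\to\infty$, we see in both cases that $\mathbb EV^\alpha/\widetilde M^\alpha$ converges. This proves (6.5).

*Case 2: $q>q_0$.* Now $\theta>1$ and $\widetilde M^\alpha=M^\alpha L^{\theta-1}$. By (6.3),
$$\|Y([h_j,2h_j))\|_\alpha\ll Mh_j^{(1-\theta)/\alpha}=\widetilde M(2^jK)^{(1-\theta)/\alpha},\qquad0\le j<J.$$
Applying (6.3) to the members of $\mathcal I_J$ in $[h_J,T)$ gives $\|Y([h_J,T))\|_\alpha\ll M\ell^c=o(\widetilde M)$. Consequently
$$\big\|S_x-Y([-K/L,K/L])\big\|_\alpha\ll\widetilde M\big(K^{(1-\theta)/\alpha}+o(1)\big).$$
For $|\tau|\le K$ we have $w(\tau/L)=(e/\pi)e^{i\tau}+O_K(1/L)$. By (6.2), $L^{-\alpha}\mathbb E|F(\sigma)|^\alpha$ is asymptotic to a constant multiple of $L^{q^2+\theta-2q}=\widetilde M^\alpha$. Lemma 6.2(a) therefore shows that $\|Y([-K/L,K/L])\|_\alpha/\widetilde M$ converges. This proves (6.5), and with it the theorem. ∎
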